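\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\def\PP{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\Nrd{{\rm Nrd}}
\def\Trd{{\rm Trd}}
\def\Br{{\rm Br}}

\title{$R$-equivalence and zero-cycles on $p$-adic hypersurfaces of low degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over every $p$-adic field we construct smooth hypersurfaces of degree $d$ in $\PP^N$, with $N$ asymptotic to $d^2$, which contain two rational points that are not rationally equivalent. When $d$ is a power of $2$ we reach $N=d^2-3$, two short of the range of rational simple connectedness.
\end{abstract}

\section{Introduction}

Let $X\subset\PP^N$ be a smooth hypersurface of degree $d$ over a $p$-adic field $K$. Two basic invariants of $X$ are Manin's set $X(K)/R$ of $R$-equivalence classes \cite{Man} and the group $A_0(X)$ of zero-cycles of degree zero modulo rational equivalence. This note is about the following problem: how large must $N$ be, in terms of $d$, to force these invariants to be trivial? Questions of this kind are surveyed in \cite[\S\S10--11]{CT}.

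We first recall what is known. If $N\geq d$ then $X(K)/R$ is finite \cite{Kol99}. The group $A_0(X)$ vanishes when $X$ has good, separably rationally connected reduction \cite{KS, Kol04}. With no assumption on the reduction, $R$-equivalence is trivial on smooth cubic hypersurfaces for $N\geq 11$ \cite{Mad}, and on smooth intersections of two quadrics for $N\geq7$ \cite{CTSSD}.

Geometry singles out the range $N\geq d^2-1$. There, in dimension at least three, $X$ is rationally simply connected by the work of de Jong and Starr \cite{dJS}. Pirutka \cite{Pir} deduced that in this range both invariants are trivial over $\C((t))$ and over function fields of complex curves.

In the other direction, the usual way to separate points over a $p$-adic field is to evaluate Brauer classes. This gives nothing once $N\geq4$, because $\Br(K)\to\Br(X)$ is then surjective. Parimala and Suresh \cite{PS} found zero-cycles on $p$-adic quadric fibrations which the Brauer group does not detect. There is a smooth cubic threefold over $\C((s))((t))$ with $A_0\neq0$ \cite{Mad}, and there are smooth quartics over $\Q(t)$ with infinitely many $R$-equivalence classes \cite[\S5]{Kol04}. Recently Scavia, Tschinkel and Zhang \cite{STZ} showed that $R$-equivalence can be finer than rational equivalence on conic bundles over $\Q_p(t)$.

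These results leave open whether, over a $p$-adic field, a bound on $N$ which is linear in $d$ could suffice. We show that it cannot, and that the bound $N\geq d^2-1$ is essentially the best one can hope for.

\begin{theo}\label{thR}
Let $K$ be a $p$-adic field, let $d\geq4$, and let $e$ be the smallest prime factor of $d$. If $2\leq N\leq d^2-2e+1$, then there is a smooth hypersurface of degree $d$ in $\PP^N_K$ with two $K$-points that are not $R$-equivalent. In particular one can take $N=d^2-3$ when $d$ is even, and $N=(d-1)^2$ for every $d$.
\end{theo}

\begin{theo}\label{thA}
Let $K$ be a $p$-adic field, let $d\geq4$ and $N\geq2$, and let $\ell$ be a prime, possibly equal to $p$. Suppose that for some $m\geq1$ one of the following holds:
\begin{enumerate}
\item[(a)] $d=\ell^m$ and $N\leq d^2-\ell^2+1$;
\item[(b)] $d>\ell^m$ and $N\leq\ell^{2m}$.
\end{enumerate}
Then there is a smooth hypersurface $X\subset\PP^N_K$ of degree $d$ with points $P,Q\in X(K)$ such that $P-Q\neq0$ in $CH_0(X)/\ell$.
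\end{theo}

For instance, every $p$-adic field carries a smooth quartic in $\PP^{13}$ with $A_0\neq0$. By (b) and the prime number theorem, for any $\varepsilon>0$ and all large $d$ there are examples whenever $2\leq N\leq(1-\varepsilon)d^2$.

At the cost of two dimensions we obtain many $R$-equivalence classes.

\begin{theo}\label{thMany}
Let $K$ be a $p$-adic field whose residue field has $q$ elements. Let $d\geq4$ be even and let $d\leq N\leq d^2-5$. There is a smooth hypersurface $X\subset\PP^N_K$ of degree $d$ with $|X(K)/R|\geq q+1$, such that some fibre of $X(K)/R\to CH_0(X)$ has at least $(q+1)/(d!)^2$ elements.
\end{theo}

The method also applies to other fields.

\begin{theo}\label{thU}
Let $K$ be a field of characteristic zero which is complete for a non-trivial non-archimedean absolute value, and let $k$ be a dense subfield. Suppose that there is an anisotropic quadratic form in $u$ variables over $K$. If $m\geq2$ and $2\leq N\leq u^m-u+1$, then there is a smooth hypersurface $X\subset\PP^N_k$ of degree $d=2^m$ with points $P,Q\in X(k)$ such that $P-Q\neq0$ in $CH_0(X_K)/2$.
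\end{theo}

{\it Remarks}
\begin{enumerate}
\item We do not prove that $R$-equivalence or $A_0$ is trivial over $p$-adic fields for $N\geq d^2-1$. Our results give only the lower bound in the problem above.

\item In Theorems \ref{thR} and \ref{thA}, the hypersurface and the two points can be defined over any dense subfield of $K$ (Proposition \ref{smooth}). Both theorems therefore hold over every number field, including those with no real place.

\item Theorem \ref{thU} allows $N=d^3-7$ over $\Q_p(t)$, and $N=d^i-2^i+1$ over $\C(t_1,\dots,t_i)$.

\item Theorem \ref{thMany} shows that the finite set $X(K)/R$ has no bound in terms of $d$ and $N$ alone.
\end{enumerate}

The proofs imitate the real case, where connected components give invariants of zero-cycles \cite{CTI}. Since $\PP^1(K)$ is totally disconnected, we join $0$ to $\infty$ by the path of Gauss absolute values in the Berkovich line \cite{Ber}. Reduced norms of division algebras stay anisotropic along this path, in a uniform way. By substituting such forms into one another, as in Lang's construction of normic forms \cite{Lan}, we build a singular hypersurface whose points along the path fall into two separated regions. We then perturb it.

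The idea of perturbing a singular hypersurface with few points is taken from Koll\'ar \cite[\S5]{Kol04}. There the parameter is transcendental, and here the uniformity lets us take it in $K$. Gauss absolute values are used to show that a rational curve has constant reduction in \cite[Prop. 3.1]{STZ}, under a hypothesis on the value group which excludes $p$-adic fields. The proof of Theorem \ref{thMany} adapts that argument.

We fix notation in \S2, prove the auxiliary results in \S3, and deduce the four theorems in \S4.

\section{Notation and conventions}

All fields have characteristic zero. For a projective variety $X$ over a field $K$, $R$-equivalence on $X(K)$ is generated by the relations $\gamma(0)\sim\gamma(\infty)$, where $\gamma:\PP^1_K\to X$ is a morphism. The group $CH_0(X)$ is the group of zero-cycles modulo the cycles $\gamma_*(T^*(0)-T^*(\infty))$. Here $C$ is a smooth projective integral curve, $\gamma:C\to X$ is a morphism, and $T:C\to\PP^1_K$ is a finite morphism.

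A {\it complete field} is a field complete for a non-trivial non-archimedean absolute value. The absolute value extends uniquely to an algebraic closure. For a vector or a polynomial, $\|\cdot\|$ is the largest absolute value of a coordinate or coefficient. For $x=(x_0,\dots,x_N)$ we write $x'=(x_1,\dots,x_N)$. We put
$$P=(1:0:0:\dots:0),\qquad Q=(0:1:0:\dots:0).$$

Let $K$ be a complete field. For $0<\rho\leq1$, let $K_\rho$ be the completion of $K(T)$ for the Gauss absolute value
$$\Big|\sum a_iT^i\Big|_\rho=\max_i|a_i|\rho^i,$$
and let $\iota_\rho:K[T]\to K_\rho$ be the inclusion. For $\rho=0$ we set $K_0=K$, $\iota_0(g)=g(0)$ and $|g|_0=|g(0)|$. For each $g\in K[T]$, the function $\rho\mapsto|g|_\rho$ is continuous on $[0,1]$. The absolute value $|\cdot|_1$ on $K(T)$ is unchanged if the coordinate $T$ is replaced by $1/T$.

We denote by $\F$ the family of fields $K_\rho$, $0\leq\rho\leq1$. For a prime $\ell$, we denote by $\F_\ell$ the family of their finite extensions of degree prime to $\ell$. The letter $\G$ stands for one of these families.

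A form $\varphi$ of degree $n$ over $K$ is {\it definite on} $\G$ if there is $c>0$ such that
$$|\varphi(x)|\geq c\|x\|^n$$
for all $M\in\G$ and all vectors $x$ over $M$. A form $f(x_0,\dots,x_N)$ of degree $d$ is {\it separating on} $\G$ if $f(P)=f(Q)=0$ and there is $c>0$ such that
\begin{equation}\label{sep}
|f(x)|\geq c\,\min(|x_0|,\|x'\|)^d
\end{equation}
for all $M\in\G$ and $x\in M^{N+1}$. In both definitions $c$ must be independent of $M$.

\section{Preparatory results}

Throughout this section $K$ is a complete field. We begin with our supply of definite forms.

\begin{lem}\label{nrd}
Let $D$ be a central division algebra of degree $n$ over $K$. Its reduced norm, written in a basis of $D$, is definite on $\F$. If $n$ is a power of $\ell$, it is definite on $\F_\ell$.
\end{lem}

\begin{proof}
Let $M$ be a complete extension of $K$ such that $D_M=D\otimes_KM$ is a division algebra. For $a\in D_M$ put $|a|=|\Nrd(a)|^{1/n}$. The reduced characteristic polynomial of $a$ is a power of its minimal polynomial, which is irreducible. Hence all its roots have absolute value $|a|$. It follows that $|\Trd(a)|\leq|a|$ and $|1+a|\leq\max(1,|a|)$. As $|\cdot|$ is multiplicative, it is a non-archimedean absolute value on $D_M$.

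Let $(e_i)$ be the chosen basis of $D$, and let $(e_i^*)$ be the dual basis for the reduced trace form. For $a=\sum x_ie_i\in D_M$ we have $x_i=\Trd(ae_i^*)$. Therefore
\begin{equation}\label{comp}
\|x\|\leq|a|\max_i|e_i^*|,\qquad |a|\leq\|x\|\max_i|e_i|.
\end{equation}
The two constants do not depend on $M$. So it suffices to show that $D_M$ is a division algebra for every $M$ in the family concerned.

Let $0<\rho\leq1$. For $a=\sum a_iT^i\in D[T]$ put $|a|_\rho=\max|a_i|\rho^i$. This function is multiplicative. Indeed, for non-zero $a$ and $b$, let $i$ and $j$ be the least indices at which the maxima are attained. Then the coefficient of $T^{i+j}$ in $ab$ has absolute value $|a_i||b_j|$. By (\ref{comp}) over $K$, the function $|\cdot|_\rho$ is bounded above and below by positive multiples of the largest Gauss absolute value of a coordinate. It therefore extends to a multiplicative norm on $D\otimes_KK(T)$, and by continuity to one on $D\otimes_KK_\rho$. This finite-dimensional algebra has no zero divisors, so it is a division algebra.

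Finally, a central division algebra of degree $n$ remains a division algebra over any finite extension of degree prime to $n$.
\end{proof}

\begin{lem}\label{quad}
An anisotropic quadratic form $\varphi$ over $K$ is definite on $\F_2$.
\end{lem}

\begin{proof}
Put $b(x,y)=\varphi(x+y)-\varphi(x)-\varphi(y)$. Let $M$ be a complete extension of $K$ over which $\varphi$ is anisotropic. For vectors $x,y$ over $M$ we have
\begin{equation}\label{cs}
|b(x,y)|^2\leq|\varphi(x)||\varphi(y)|.
\end{equation}
Otherwise $x$ and $y$ are non-zero, and the Newton polygon of $\lambda\mapsto\varphi(x+\lambda y)$ has two slopes. This polynomial then has two distinct roots in $M$, and one of them gives a non-zero isotropic vector.

In (\ref{cs}), let $y$ run through the basis dual to the standard one with respect to $b$. We get $|\varphi(x)|\geq c\|x\|^2$, with $c$ independent of $M$. By Springer's theorem on extensions of odd degree, it remains to show that $\varphi$ is anisotropic over $K_\rho$ for $\rho>0$.

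Let $x=\sum v_iT^i\neq0$, where the $v_i$ are vectors over $K$. Put $\mu=\max|\varphi(v_i)|^{1/2}\rho^i$, and let $i$ be the least index attaining this maximum. The coefficient of $T^{2i}$ in $\varphi(x)$ is
$$\varphi(v_i)+\sum_{j<i}b(v_j,v_{2i-j}).$$
By (\ref{cs}) the first term is strictly larger than the others. Hence $|\varphi(x)|_\rho\geq\mu^2\geq c\|x\|^2$, the norm of $x$ being taken in $K_\rho$. By homogeneity and density, the inequality $|\varphi(x)|_\rho\geq c\|x\|^2$ holds for all vectors over $K_\rho$.
\end{proof}

The next lemma produces separating forms in many variables.

\begin{lem}\label{build}
Let $\varphi$ and $\psi$ be definite on $\G$, in $r$ and $s$ variables respectively. Let $y_1,\dots,y_r$ be disjoint blocks of $s$ new variables.
\begin{enumerate}
\item[(i)] The form $\varphi(\psi(y_1),\dots,\psi(y_r))$ is definite on $\G$.
\item[(ii)] For $a\geq1$, the form $x_0^a\,\psi(x_1,\dots,x_s)$ is separating on $\G$.
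\item[(iii)] If $h(x)$ is separating on $\G$ and $\deg h=\deg\psi$, then $\varphi(h(x),\psi(y_2),\dots,\psi(y_r))$ is separating on $\G$.
\item[(iv)] A separating form remains separating if some of the variables other than $x_0,x_1$ are set equal to zero and discarded.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (i), (ii) and (iv) follow at once from the definitions. For (iii), put $e=\deg\psi$ and $t=\min(|x_0|,\|(x',y_2,\dots,y_r)\|)$. If the norm in this formula is attained in $x'$, then $|h(x)|\geq ct^e$. If it is attained in $y_j$, then $|\psi(y_j)|\geq ct^e$. In either case the argument of $\varphi$ has norm at least $ct^e$, which gives (\ref{sep}). At $P$ and at $Q$ every argument of $\varphi$ vanishes.
\end{proof}

We will count points by means of their Chow form.

\begin{lem}\label{count}
Let $x^{(1)},\dots,x^{(s)}$ be non-zero vectors over an algebraic closure of a complete field. Let $\Psi$ be a non-zero scalar multiple of
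$$\prod_{\sigma=1}^s\big(x^{(\sigma)}_0U_0+\dots+x^{(\sigma)}_NU_N\big),$$
and write $\Psi=\sum_jU_0^j\,\Psi_j(U_1,\dots,U_N)$. Fix $r>0$, and consider the indices $j$ for which $r^j\|\Psi_j\|$ is maximal. The least of them is the number of vectors $x=x^{(\sigma)}$ with $\|x'\|<r|x_0|$. The greatest is the number of those with $\|x'\|\leq r|x_0|$.
\end{lem}

\begin{proof}
Apply Gauss's lemma, giving $U_0$ the weight $r$ and the other variables the weight $1$. For some constant $\lambda>0$ and all $r>0$ we obtain
$$\max_jr^j\|\Psi_j\|=\lambda\prod_\sigma\max\big(r|x_0^{(\sigma)}|,\|(x^{(\sigma)})'\|\big).$$
Take logarithms, and compare the left and right derivatives with respect to $\log r$.
\end{proof}

Call a point $x$ of $\PP^N$ {\it inner} if $\|x'\|<|x_0|$. Thus $P$ is inner and $Q$ is not. Conditions of this kind make sense for closed points over a complete field, since conjugate elements have the same absolute value. The following proposition is the main step.

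\begin{prop}\label{gap}
Let $X\subset\PP^N_K$ be a closed subvariety. Suppose that for $M\in\G$ no point of $X(M)$ satisfies
\begin{equation}\label{band}
\tfrac12|x_0|\leq\|x'\|\leq2|x_0|.
\end{equation}
\begin{enumerate}
\item[(i)] If $\G=\F$, then a point of $X(K)$ which is $R$-equivalent to an inner point is inner.
\item[(ii)] If $\G=\F_\ell$, then the formula
$$\sum_xn_x\,x\ \longmapsto\sum_{x\ \mathrm{inner}}n_x[K(x):K]$$
defines a homomorphism $CH_0(X)\to\Z/\ell$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\gamma:C\to X$ and $T:C\to\PP^1_K$ be as in \S2, and let $s$ be the degree of $T$. For (i) we take $C=\PP^1_K$ with $T$ the identity, so that $s=1$. For $\rho\in[0,1]$, the map $\iota_\rho$ defines a $K_\rho$-point of $\PP^1$. Push forward the fibre of $T$ over this point by $\gamma$. This gives an effective zero-cycle $z_\rho$ of degree $s$ on $X_{K_\rho}$, and $z_0=\gamma_*T^*(0)$.

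We first write down a single Chow form for all the $z_\rho$. Let $\gamma=(b_0:\dots:b_N)$ with $b_i\in K(C)$. Multiply
$$N_{K(C)/K(T)}(b_0U_0+\dots+b_NU_N)$$
by an element of $K(T)^*$ so that its coefficients lie in $K[T]$ and have no common factor. Call the result $\Psi$. Up to a factor in $K^*$, it does not depend on the choice of the $b_i$. We claim that $\iota_\rho\Psi$ has the form required in Lemma \ref{count}, the vectors being the geometric points of $z_\rho$ counted with multiplicity.

For $\rho>0$ this holds because the norm commutes with extension of scalars. For $\rho=0$, let $A=K[T]_{(T)}$ and let $B$ be the integral closure of $A$ in $K(C)$. Then $B$ is a semilocal principal ideal domain, free of rank $s$ over $A$. We may therefore choose the $b_i$ in $B$ so that they generate the unit ideal. The norm now has coefficients in $A$. Its reduction modulo $T$ is the norm from $B/TB$ to $K$, which is the product of the linear forms attached to the geometric points of $z_0$. This product is non-zero, so the norm differs from $\Psi$ by a unit of $A$. The claim follows.

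For $r\in[\frac12,2]$, let $\nu_r(\rho)$ be the number of geometric points of $z_\rho$ with $\|x'\|<r|x_0|$, counted with multiplicity. A point which contributes to exactly one of $\nu_r(\rho)$ and $\nu_1(\rho)$ satisfies (\ref{band}). In case (ii), every closed point of $X_{K_\rho}$ satisfying (\ref{band}) has degree divisible by $\ell$. Hence
\begin{equation}\label{cong}
\nu_r(\rho)\equiv\nu_1(\rho)\pmod\ell.
\end{equation}
In case (i) the cycle $z_\rho$ is a $K_\rho$-point, so $\nu_r(\rho)=\nu_1(\rho)$.

Fix $\rho_0\in[0,1]$. Choose $r\in[\frac12,2]$ such that no geometric point of $z_{\rho_0}$ has $\|x'\|=r|x_0|$. By Lemma \ref{count}, the maximum of the numbers $r^j\|\iota_{\rho_0}\Psi_j\|$ is attained only at $j=\nu_r(\rho_0)$. Each function $\rho\mapsto\|\iota_\rho\Psi_j\|$ is continuous. So for $\rho$ near $\rho_0$ the maximum is attained only at the same index, and Lemma \ref{count} gives $\nu_r(\rho)=\nu_r(\rho_0)$.

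It follows that $\nu_1$ is locally constant on $[0,1]$ in case (i). By (\ref{cong}), it is locally constant modulo $\ell$ in case (ii). Thus $\gamma_*T^*(0)$ and $z_1$ have the same number of inner geometric points, exactly in case (i) and modulo $\ell$ in case (ii).

Replacing $T$ by $1/T$ does not change $z_1$. The same conclusion therefore holds for $\gamma_*T^*(\infty)$, and both assertions follow.
\end{proof}

\begin{prop}\label{smooth}
Let $k$ be a dense subfield of $K$, let $N\geq2$, and let $f(x_0,\dots,x_N)$ be a form of degree $d$ which is separating on $\G$. There is a smooth hypersurface $X\subset\PP^N_k$ of degree $d$ through $P$ and $Q$ with the following property. If $\G=\F$, then $P$ and $Q$ are not $R$-equivalent on $X_K$. If $\G=\F_\ell$, then $P-Q\neq0$ in $CH_0(X_K)/\ell$.
\end{prop}

\begin{proof}
Consider the affine space of forms of degree $d$ vanishing at $P$ and $Q$. The forms defining a smooth hypersurface make up a Zariski open subset. It is non-empty, because over an algebraic closure any two points of a smooth hypersurface can be moved to $P$ and $Q$. Its $k$-points are therefore dense in the $K$-points of the affine space. Choose such a $k$-point $g$ with $\|g-f\|<2^{-d}c$, where $c$ is as in (\ref{sep}). Let $X$ be the hypersurface $g=0$.

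Let $M\in\G$, and let $x\in M^{N+1}$ satisfy (\ref{band}) and $\|x\|=1$. Then $\min(|x_0|,\|x'\|)\geq\frac12$. Hence
$$|f(x)|\geq2^{-d}c>|g(x)-f(x)|,$$
so $g(x)\neq0$. Proposition \ref{gap} thus applies to $X_K$. The result follows because $P$ is inner and $Q$ is not.
\end{proof}

For Theorem \ref{thMany} we also need a standard fact, which goes back to Roitman \cite{Roi}.

\begin{lem}\label{roit}
Let $X\subset\PP^N_K$ be a smooth hypersurface of degree $d\leq N$. For $x,y\in X(K)$ we have $d!\,(x-y)=0$ in $CH_0(X)$.
\end{lem}

\begin{proof}
Let $\eta\in CH_0(X)$ be the pull-back of the class of a line in $\PP^N$. Consider the lines through $x$ on which the equation of $X$ vanishes to order at least $d$ at $x$. They form a subscheme $Z\subset\PP^{N-1}$ defined by forms of degrees $1,\dots,d-1$. Since $d-1\leq N-1$, the scheme $Z$ supports a zero-cycle of degree $(d-1)!$ \cite[Ch. 2]{Ful}.

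A point of $Z$ over a finite extension $K'/K$ gives a line whose intersection class with $X_{K'}$ is $d\,x$, whether or not the line lies on $X_{K'}$. Pushing forward, we get $[K':K](d\,x-\eta)=0$. Hence $d!\,x=(d-1)!\,\eta$, and the same holds for $y$.
\end{proof}

\section{Proofs of the main results}

A $p$-adic field has a central division algebra of every degree $n\geq1$. We fix one for each $n$ and write $\mathrm N_n$ for its reduced norm. This is a form of degree $n$ in $n^2$ variables, to which Lemma \ref{nrd} applies.

\medskip
{\it Proof of Theorem \ref{thR}:} Write $d=ne$ and put
$$f=\mathrm N_n\big(x_0\,\mathrm N_{e-1}(x_1,\dots,x_{(e-1)^2}),\ \mathrm N_e(y_2),\dots,\mathrm N_e(y_{n^2})\big),$$
where each $y_j$ is a block of $e^2$ variables. By Lemmas \ref{nrd} and \ref{build}, this form of degree $d$ is separating on $\F$. The number of variables other than $x_0$ is
$$(e-1)^2+(n^2-1)e^2=d^2-2e+1.$$
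Use Lemma \ref{build}(iv) to reduce this number to $N$, and apply Proposition \ref{smooth}.
\qed

\medskip
{\it Proof of Theorem \ref{thA}:} In case (a), put $n=\ell^{m-1}$ and
$$f=\mathrm N_n\big(x_0^{\ell-1}x_1,\ \mathrm N_\ell(y_2),\dots,\mathrm N_\ell(y_{n^2})\big).$$
There are $1+(n^2-1)\ell^2=d^2-\ell^2+1$ variables other than $x_0$. In case (b), put $n=\ell^m$ and
$$f=x_0^{d-n}\,\mathrm N_n(x_1,\dots,x_{n^2}).$$
In both cases $f$ has degree $d$, and every division algebra involved has degree a power of $\ell$. So $f$ is separating on $\F_\ell$ by Lemmas \ref{nrd} and \ref{build}. We conclude by Lemma \ref{build}(iv) and Proposition \ref{smooth}.
\qed

\medskip
{\it Proof of Theorem \ref{thMany}:} Let $\mathcal O$ be the ring of integers of $K$ and $\kappa$ its residue field. An elliptic curve over $\kappa$ and its quadratic twist have $2q+2$ rational points between them. So there is an elliptic curve $\overline E$ with $|\overline E(\kappa)|\geq q+1$. Embed it in $\PP^3_\kappa$ as an intersection of two quadrics, and lift these to quadratic forms $h_1,h_2$ over $\mathcal O$ in $x=(x_0,\dots,x_3)$. They define a smooth proper curve over $\mathcal O$, with generic fibre $E$. Choose an origin $O\in E(K)$ lifting that of $\overline E$. By Hensel's lemma, reduction is a surjective homomorphism $E(K)\to\overline E(\kappa)$.

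Write $d=2n$ and put
$$f=\mathrm N_n\big(h_1(x),\ h_2(x),\ \mathrm N_2(y_3),\dots,\mathrm N_2(y_{n^2})\big).$$
This form has $4+4(n^2-2)=d^2-4$ variables. Set some of the variables in $y=(y_3,\dots,y_{n^2})$ equal to zero so that $N+1$ variables remain in all. By Lemma \ref{nrd} there is $c>0$ such that over every $K_\rho$ we have
\begin{equation}\label{tube}
|f(x,y)|\geq c\,\max\big(|h_1(x)|,|h_2(x)|,\|y\|^2\big)^n.
\end{equation}

We regard $E$ as a curve in the subspace $y=0$ of $\PP^N$, so that $f$ vanishes on $E$. The ideal of $E$ is generated in degree at most $2$. By Bertini's theorem, a general hypersurface of degree $d$ containing $E$ is smooth away from $E$. It is also smooth along $E$, because being singular at a given point of this curve imposes $N-1\geq2$ independent conditions. We can therefore choose a form $g$ of degree $d$, with $\|g-f\|<c$, which defines a smooth hypersurface $X$ containing $E$.

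Take a point of $X(K_\rho)$, with coordinates $(x,y)$ of norm $1$. Then $|f(x,y)|<c$, so by (\ref{tube}) the point reduces to a point of $\overline E$. The residue field of $K_\rho$ is either $\kappa$ or a rational function field in one variable over $\kappa$. As $\overline E$ has genus one, the reduction lies in $\overline E(\kappa)$ in both cases. In particular we get a map $X(K)\to\overline E(\kappa)$, which is surjective because $E\subset X$.

We claim that this map factors through $X(K)/R$. Let $\gamma=(\gamma_0:\dots:\gamma_N):\PP^1_K\to X$ be a morphism, where the $\gamma_i\in K[T]$ have no common factor. For $a\in\overline E(\kappa)$, choose a lift $(a_0,\dots,a_N)\in\mathcal O^{N+1}$ of norm $1$. The point $\iota_\rho(\gamma)\in X(K_\rho)$ reduces to $a$ if and only if
$$\max_{i,j}|a_i\gamma_j-a_j\gamma_i|_\rho<\max_i|\gamma_i|_\rho.$$
This is an open condition on $\rho$. As $a$ varies we obtain a partition of $[0,1]$ into open sets, so only one of them is non-empty. Thus $\gamma(0)$ has the same reduction as $\iota_1(\gamma)$. Replacing $T$ by $1/T$, we see that $\gamma(\infty)$ does too. This proves the claim, and hence $|X(K)/R|\geq q+1$.

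Finally, let $b\in E(K)$, and let $b'$ be its multiple by $d!$ for the group law. The cycle $b'-O$ is rationally equivalent on $E$ to $d!\,(b-O)$, which is zero in $CH_0(X)$ by Lemma \ref{roit}. So all the points $b'$ have the same class in $CH_0(X)$. Their reductions fill the subgroup $d!\,\overline E(\kappa)$, which has at least $(q+1)/(d!)^2$ elements. Points with different reductions are not $R$-equivalent, and the theorem follows.
\qed

\medskip
{\it Proof of Theorem \ref{thU}:} Let $\psi$ be an anisotropic quadratic form in $u$ variables over $K$. It is definite on $\F_2$ by Lemma \ref{quad}. Applying Lemma \ref{build}(i) repeatedly, we obtain a form $\varphi$ of degree $2^{m-1}$ in $r=u^{m-1}$ variables which is definite on $\F_2$. Then
$$f=\varphi\big(x_0x_1,\ \psi(y_2),\dots,\psi(y_r)\big)$$
has degree $2^m$ and is separating on $\F_2$. It has $1+(r-1)u=u^m-u+1$ variables other than $x_0$. We conclude by Lemma \ref{build}(iv) and Proposition \ref{smooth}.
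\qed

\end{document}
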